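\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Uniqueness and nonuniqueness of infinity ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the principal $\infty$-eigenvalue is simple in every bounded convex domain of $\R^n$. This settles the problem left open by Hynd, Smart and Yu. It is enough that the domain be star-shaped with respect to a largest inscribed ball, and no smaller ball will do. We also classify the infinity ground states of their dumbbell, for every width of the handle. The main tool is a comparison principle valid in all bounded domains.
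\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, and let $d(x)=\dist(x,\R^n\setminus\Omega)$. An \emph{infinity ground state} is a function $u\in C(\bar\Omega)$, positive in $\Omega$, which solves
\begin{equation}\label{eq}
\begin{cases}
\max\left\{\lambda_\infty-\dfrac{|Du|}{u},\ \Delta_\infty u\right\}=0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega
\end{cases}
\end{equation}
in the viscosity sense. Here $\Delta_\infty u=D^2u\,Du\cdot Du$ and $\lambda_\infty=1/\max d$. Juutinen, Lindqvist and Manfredi \cite{JLM} showed that the normalized first Dirichlet eigenfunctions $u_p$ of the $p$-Laplacian converge along subsequences, as $p\to\infty$, to solutions of \eqref{eq}. These limits are called \emph{variational} ground states.

They asked whether $\lambda_\infty$ is \emph{simple}, that is, whether any two ground states are proportional. Yu \cite{Yu} proved that it is when $d$ itself is a ground state. Hynd, Smart and Yu \cite{HSY} proved that it is not in the planar dumbbell
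\[
D_\delta=B_1(-5e_1)\cup\big((-5,5)\times(-\delta,\delta)\big)\cup B_1(5e_1)
\]
if $\delta$ is small enough, and they left the convex case open. That case is recorded as open again in \cite{CF,BLL}, and the finer theory in convex domains \cite{CF,LL,BLL} concerns variational ground states only. Da Silva, Rossi and Salort \cite{DRS} showed that there is a largest ground state with maximum $1$, and conjectured that it is the limit of $u_p$.

After a dilation we may and do assume that $\max d=1$, so that $\lambda_\infty=1$. The set $H=\{d=1\}$ is the \emph{high ridge}. We say that $\Omega$ is star-shaped with respect to a ball $B$ if it contains every segment joining a point of $B$ to a point of $\Omega$. Our main result is the following.

\begin{theo}\label{simple}
If $\Omega$ is convex, then $\lambda_\infty(\Omega)$ is simple. More generally, $\lambda_\infty(\Omega)$ is simple if $\Omega$ is star-shaped with respect to a ball of radius $1$.
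\end{theo}

No smoothness is assumed. In these domains the whole family $u_p$ therefore converges, and the conjecture of \cite{DRS} holds. In a convex domain, variational ground states are log-concave by a theorem of Sakaguchi \cite{S} (see \cite{LL}). Hence so is every ground state, which answers a question in \cite{BLL}.

Next we extend the theorem of \cite{HSY} to all widths and find all the ground states.

\begin{theo}\label{dumbbell}
For every $\delta\in(0,1)$ there is $c_\delta\in(0,\delta]$ such that $u\mapsto(u(-5e_1),u(5e_1))$ is a bijection from the ground states of $D_\delta$ onto
\[
\{(a,b)\in(0,\infty)^2:\ c_\delta\le a/b\le1/c_\delta\}.
\]
\end{theo}

By symmetry, the variational ground states have $a=b$. The range of $\delta$ is optimal, since $D_1$ is convex. In fact a handle is not needed for nonuniqueness.

\begin{theo}\label{nonsimple}
The eigenvalue $\lambda_\infty(\Omega)$ is not simple in each of the following cases:
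\begin{itemize}
\item[(i)] $\Omega=B_1(-\ell e_1)\cup B_1(\ell e_1)$ with $0<\ell<1$;
\item[(ii)] $\partial\Omega$ is of class $C^1$ and $H$ is disconnected.
\end{itemize}
There is also a planar domain in which $H$ is a single point and $\lambda_\infty$ is not simple.
\end{theo}

The domain in (i) is star-shaped with respect to $B_{1-\ell}(0)$. Thus the radius $1$ in Theorem \ref{simple} cannot be lowered.

Our uniqueness statements come from one comparison principle. Consider nonnegative functions in $C(\bar\Omega)$ that vanish on $\partial\Omega$. Such a function $u$ is a \emph{subsolution} if every $C^2$ function $\varphi$ touching it from above at a point of $\Omega$ satisfies $|D\varphi|\le u$ or $\Delta_\infty\varphi\ge0$ there. Such a function $U$ is a \emph{supersolution} if it is positive in $\Omega$ and every $\varphi$ touching it from below satisfies $|D\varphi|\ge U$ and $\Delta_\infty\varphi\le0$. A ground state is a function that is both.

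A \emph{ray} of $u$ from $x$, with direction $\theta\in S^{n-1}$, is a segment $\{x+t\theta:0\le t<1\}\subset\Omega$ such that $x+\theta\in\partial\Omega$ and
\[
Du(x+t\theta)=-u(x)\theta\qquad\text{for }0<t<1 .
\]
We call $x$ a \emph{hub} of $u$ if $0$ lies in the convex hull of the directions of the rays from $x$.

\begin{theo}\label{comparison}
Let $u$ be a subsolution and $U$ a supersolution in a bounded domain $\Omega$. If $u\le U$ at every hub of $u$, then $u\le U$ in $\Omega$. If $\partial\Omega$ is of class $C^1$, this remains true when only rays orthogonal to $\partial\Omega$ are counted.
\end{theo}

So in a $C^1$ domain, ground states are determined by their values on a set defined by the geometry alone: the points from which unit segments run normally to the boundary, with $0$ in the convex hull of their directions. Hubs play the role of the Aubry set of a Hamilton--Jacobi equation \cite{FS}. By the last part of Theorem \ref{nonsimple}, they need not lie in $H$. We do not obtain a geometric condition that is necessary and sufficient for simplicity in every domain, and we do not decide whether $u_p$ always converges.

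Here is an outline of the proof. The supremum of $u/U$ need not be attained inside $\Omega$. We therefore raise $U$ to a supersolution $U_s$ whose slope is at least $s$, by the patching construction of Crandall, Gunnarsson and Wang \cite{CGW}. The key is the choice of $s$. At the last value of $s$ before $\sup u/U_s$ drops, a multiple of $u$ touches $U_s$, and it does so only where the slope equals $s$ (Lemma \ref{select}). This makes it possible to linearize the equation on the touching set (Lemma \ref{doubling}). A propagation argument in the manner of Bony \cite{Bo} then shows that the touching set consists of rays issuing from hubs (Lemma \ref{structure}). For Theorem \ref{simple}, we form Minkowski combinations of the largest ground state with a cone, in the spirit of \cite{ALL}, and find that its hubs lie in $H$. The nonuniqueness statements follow from Perron's method with explicit supersolutions.

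\section{Proof of the comparison principle}

We write $L_w(x)=\lim_{r\to0}\operatorname{Lip}(w,B_r(x))$. This is an upper semicontinuous function of $x$.

We recall the cone estimates of \cite{CEG,Cr}. Let $U\in C(\bar\Omega)$ be nonnegative with $\Delta_\infty U\le0$. Then $U$ is locally Lipschitz. For $0<r\le d(x)$, its minimum over $\bar B_r(x)$ is attained at some $y\in\partial B_r(x)$. The quotient $(U(x)-U(y))/r$ is nondecreasing in $r$ and tends to $L_U(x)$ as $r\to0$. Moreover,
\begin{equation}\label{slope}
L_U(x)\le\frac{U(x)-U(y)}{r}\le L_U(y)\qquad\text{if }r<d(x).
\end{equation}
Consequently, for all $x,x'\in\Omega$,
\begin{equation}\label{cone}
d(x)L_U(x)\le U(x),\qquad U(x')\ge U(x)\Big(1-\frac{|x-x'|}{d(x)}\Big).
\end{equation}
Also, a smooth function touching $U$ from below at $x$ has gradient of length $L_U(x)$. Points admitting such a function are dense, so $L_U\ge U$ for every supersolution $U$.

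Subsolutions obey a restricted comparison with cones.

\begin{lem}\label{sub}
Let $u$ be a subsolution.
\begin{itemize}
\item[(i)] Let $G\subset\Omega$ be open, $y\notin G$ and $k\ge\sup_Gu$. If $u\le a+k|\cdot-y|$ on $\partial G$, then the same holds in $G$.
\item[(ii)] $u$ is Lipschitz with constant $\max u$. In particular $u\le(\max u)\,d$.
\item[(iii)] If $u\le W$ near $x$ with equality at $x$, then $L_u(x)\le\max\{u(x),L_W(x)\}$.
\end{itemize}
\end{lem}

\begin{proof}
If (i) fails, then for small $\eps>0$ the difference between $u$ and $\varphi=(k+\eps)|\cdot-y|-\eps^2|\cdot-y|^2$ has a maximum in $G$. There $|D\varphi|>k\ge u$ and $\Delta_\infty\varphi<0$, which is impossible. For (ii), apply (i) with $y\in\bar\Omega$, $G=\Omega\setminus\{y\}$ and $a=u(y)$.

For (iii), let $k>\max\{u(x),L_W(x)\}$. Choose $r$ so small that $u<k$ in $B_r(x)$ and $u<u(x)+kr$ on $\partial B_r(x)$. For all $y$ near $x$ we have $u\le u(y)+k|\cdot-y|$ on $\partial B_r(x)$, and hence in $B_r(x)$ by (i).
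\end{proof}

Let $U$ be a supersolution and $s>0$. The set $V_s=\{x\in\Omega:L_U(x)<s\}$ is open. Following \cite{CGW}, put $U_s=U$ on $\bar\Omega\setminus V_s$, and
\[
U_s(x)=\inf\{U(y)+s\operatorname{length}(\gamma)\}\qquad\text{for }x\in V_s .
\]
The infimum is over paths $\gamma$ from $x$ to a point $y\in\partial V_s$ which lie in $V_s$ except for $y$. We need to know that this construction preserves the inequality $L_U\ge U$, so we give the whole proof.

\begin{lem}\label{patch}
The function $U_s$ is a supersolution, $U_s\ge U$, and $L_{U_s}=\max\{L_U,s\}$. If $s<s'$, then $U_s\le U_{s'}\le(s'/s)U_s$.
\end{lem}

\begin{proof}
Since $L_U<s$ along admissible paths, $U_s\ge U$. Let $x_0\in V_s$ and $\sigma=L_U(x_0)\ge U(x_0)>0$. Define $x_{j+1}$ as a minimum point of $U$ on $\partial B_{r_j}(x_j)$, where $r_j=\frac12\dist(x_j,\partial V_s)$. By \eqref{slope}, $L_U(x_j)\ge\sigma$ and $U(x_j)-U(x_{j+1})\ge\sigma r_j$ for all $j$. So the polygonal path through the $x_j$ converges to some $y\in\partial V_s$, and its length is at most $(U(x_0)-U(y))/\sigma$. As $s>\sigma$, we obtain
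\begin{equation}\label{upper}
U\le U_s\le sU/L_U\le s\qquad\text{in }V_s .
\end{equation}

By definition, $U_s$ is locally $s$-Lipschitz in $V_s$, and $U_s(x)\le U(y)+s|x-y|$ whenever $[x,y)\subset V_s$ and $y\notin V_s$. Together with $U_s\ge U$, this shows that $U_s\in C(\bar\Omega)$. It also shows that $U_s$ is $k$-Lipschitz on any ball in $\Omega$ on which $U$ is, provided $k\ge s$. Hence $L_{U_s}\le\max\{L_U,s\}$.

For each $x\in\Omega$ and all small $r$,
\begin{equation}\label{descent}
\min_{\bar B_r(x)}U_s\le U_s(x)-r\max\{L_U(x),s\}.
\end{equation}
For $x\in V_s$ this follows from the definition. For $x\notin V_s$, the point $y$ in \eqref{slope} is outside $V_s$, so $U_s=U$ at both $x$ and $y$. Thus $L_{U_s}=\max\{L_U,s\}$, and $L_{U_s}\ge U_s$ by \eqref{upper}.

If $\varphi$ touches $U_s$ from below at $x$, then $|D\varphi(x)|=L_{U_s}(x)$ by \eqref{descent}. Comparing \eqref{descent} with
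\[
\min_{\bar B_r(x)}\varphi=\varphi(x)-r|D\varphi(x)|+\frac{r^2\Delta_\infty\varphi(x)}{2|D\varphi(x)|^2}+o(r^2)
\]
gives $\Delta_\infty\varphi(x)\le0$. So $U_s$ is a supersolution. Finally $(U_s)_{s'}=U_{s'}$, and the last assertion is \eqref{upper} applied to $U_s$ and $s'$.
\end{proof}

\begin{lem}\label{select}
Let $u$ be a subsolution and $U$ a supersolution, with $u>U$ somewhere. Then there are a positive multiple $v$ of $u$ and a supersolution $W$ such that
\begin{itemize}
\item[(i)] $v\le W$ and $L_W\ge1$ in $\Omega$;
\item[(ii)] for each $k>1$ there is $\gamma_k<1$ with $v\le\gamma_kW$ on $\{L_W\ge k\}$;
\item[(iii)] the set $Z=\{x\in\Omega:v(x)=W(x)\}$ is nonempty, and $u>U$ on $Z$.
\end{itemize}
\end{lem}

\begin{proof}
Let $M(s)=\sup_\Omega u/U_s$. We have $U_s\ge sd$ by \eqref{cone}, so $M(s)\le(\max u)/s$. By Lemma \ref{patch}, $M$ is continuous and nonincreasing. If $u(x_1)>U(x_1)$ and $s_0=U(x_1)$, then $x_1\notin V_{s_0}$, so $M(s_0)>1$. Let $s$ be the largest number with $M(s)=M(s_0)$, and set
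\[
v=\frac{u}{sM(s)},\qquad W=\frac{U_s}{s}.
\]
Then $\sup v/W=1$ and (i) holds. Where $L_W\ge k>1$ we have $U_s=U=U_{ks}$. This gives (ii) with $\gamma_k=M(ks)/M(s)$. On $Z$ we have $u=M(s)U_s>U$.

Suppose $Z$ is empty. Then $v\le\gamma W$ on the compact set $\{W\ge\frac12\}$ for some $\gamma\in(\frac12,1)$. In $G=\Omega\cap\{W<\frac12\}$, the functions $v$ and $\gamma W$ are respectively a subsolution and a supersolution of
\[
\min\{|Dw|-\tfrac12,\,-\Delta_\infty w\}=0 .
\]
By Jensen's comparison principle for this equation \cite{J}, the inequality $v\le\gamma W$ on $\partial G$ extends to $G$. This contradicts $\sup v/W=1$.
\end{proof}

We fix $v$, $W$ and $Z$ for the rest of this section. By (i) and (ii),
\begin{equation}\label{onZ}
W\le L_W=1\qquad\text{on }Z.
\end{equation}
Let $J$ be the set of $(x,\theta)\in Z\times S^{n-1}$ for which there are points $a_j\ne b_j$ tending to $x$ with
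\begin{equation}\label{chords}
\frac{b_j-a_j}{|b_j-a_j|}\to\theta,\qquad\frac{v(a_j)-W(b_j)}{|b_j-a_j|}\to1 .
\end{equation}
The set $J$ is closed in $\Omega\times S^{n-1}$. It is nonempty: for $x\in Z$, take $a_j=x$ and let $b_j$ minimize $W$ on small spheres about $x$.

The next lemma is a linearization of the equation on $J$. For functions of $(x,w)\in\R^n\times\R$, we write $\partial_\theta=\theta\cdot D_x-\partial/\partial w$.

\begin{lem}\label{doubling}
Let $\xi\in\R^n$, $\phi\in C^2(\R^{n+1})$ and $K>0$. Suppose that $(x_0,\theta_0)\in J$ maximizes
\[
h(x,\theta)=\xi\cdot\theta+\phi(x,W(x))
\]
among all $(x,\theta)\in J$ with $x$ near $x_0$. Then at least one of the following holds at $(x_0,W(x_0))$:
\begin{itemize}
\item[(a)] $W(x_0)=1$ and $\partial_{\theta_0}\phi\le\xi\cdot\theta_0+K$;
\item[(b)] $\partial_{\theta_0}^2\phi\le3|D_x\phi|^2/K$.
\end{itemize}
\end{lem}

\begin{proof}
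Let $B\Subset B'\Subset\Omega$ be small balls centered at $x_0$. We may assume that $(x_0,\theta_0)$ is the only maximizer with $x\in\bar B$. Indeed, we can replace $\phi$ by $\phi-|x-x_0|^4$ and $\xi$ by $\xi+\eta\theta_0$, and let $\eta\downarrow0$ at the end. On $\bar B\times\bar B'$ define
\[
\Phi_\eps(x,y)=v(x)+\eps\phi(x,v(x))-W(y)-\frac{|y-x-\eps\xi|^2}{2\eps K}.
\]

\emph{Step 1: a lower bound for the maximum.} Take $a_j,b_j$ as in \eqref{chords} for $(x_0,\theta_0)$, and let $l_j=|b_j-a_j|$. By \eqref{onZ} there are $\omega_j\downarrow0$ such that $W$ is $(1+\omega_j)$-Lipschitz on $B_{2l_j}(a_j)$ and $v(a_j)-W(b_j)\ge(1-\omega_j)l_j$. Put $\eps_j=\sqrt{\omega_j}\,l_j$ and $c_j=a_j+\eps_j(\xi+K\theta_0)$. Then
\[
v(a_j)-W(c_j)\ge(1-\omega_j)l_j-(1+\omega_j)|b_j-c_j|=\eps_j\big(\xi\cdot\theta_0+K+o(1)\big).
\]
Evaluating $\Phi_{\eps_j}$ at $(a_j,c_j)$, we get
\begin{equation}\label{lower}
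\max\Phi_{\eps_j}\ge\eps_j\big(h(x_0,\theta_0)+K/2+o(1)\big).
\end{equation}

\emph{Step 2: the maximum points.} Let $(x_j,y_j)$ maximize $\Phi_{\eps_j}$. Since $v\le W$ and $W$ is Lipschitz on $\bar B'$, \eqref{lower} gives $|x_j-y_j|=O(\eps_j)$ and $W(x_j)-v(x_j)=O(\eps_j)$. Along a subsequence, $x_j,y_j\to\bar x\in Z\cap\bar B$. Set
\[
q_j=\frac{y_j-x_j-\eps_j\xi}{\eps_jK},\qquad W_j(z)=\frac{W(y_j+\eps_jz)-W(y_j)}{\eps_j}.
\]
Maximality in $y$ gives $W_j(z)\ge-q_j\cdot z-|z|^2/(2K)$. In particular $|q_j|=L_W(y_j)$, which tends to $1$ by \eqref{onZ}. Passing to a subsequence, $q_j\to\bar\theta\in S^{n-1}$, and $W_j$ converges locally uniformly to a $1$-Lipschitz function $W_\infty$.

Let $N>0$. By \eqref{slope} and $L_W\ge1$, we have $W_\infty(Ne)\le-N$ for some unit vector $e$. Hence $W_\infty(te)=-t$ for $0\le t\le N$, and the quadratic lower bound forces $e=\bar\theta$. Therefore $W_\infty(N\bar\theta)=-N$ for every $N$, and
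\[
W_\infty(z)\le\lim_{N\to\infty}\big(|z-N\bar\theta|-N\big)=-\bar\theta\cdot z .
\]
The pairs $x_j$, $y_j+N\eps_j\bar\theta$, with $N\to\infty$ slowly, show that $(\bar x,\bar\theta)\in J$. Moreover,
\begin{equation}\label{gap}
v(x_j)-W(y_j)\le\eps_jW_j(-\xi-Kq_j)\le\eps_j\big(\xi\cdot\bar\theta+K+o(1)\big).
\end{equation}
Thus $\max\Phi_{\eps_j}\le\eps_j(h(\bar x,\bar\theta)+K/2+o(1))$. By \eqref{lower}, $(\bar x,\bar\theta)=(x_0,\theta_0)$. In particular $(x_j,y_j)$ is an interior maximum for large $j$.

\emph{Step 3: the equations.} We drop the index from $\eps_j$ and $q_j$, and evaluate derivatives of $\phi$ at $(x_j,v(x_j))$. Let $\tilde v=v+\eps\phi(\cdot,v)$. The theorem of sums \cite[Theorem 3.2]{CIL} gives symmetric matrices $X,Y$ with $(-q,X)\in\bar J^{2,+}\tilde v(x_j)$, $(-q,Y)\in\bar J^{2,-}W(y_j)$ and
\[
X\alpha\cdot\alpha-Y\beta\cdot\beta\le\frac{3}{\eps K}|\alpha-\beta|^2\qquad\text{for all }\alpha,\beta\in\R^n.
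\]
Since $W$ is a supersolution, $|q|\ge W(y_j)$ and $Yq\cdot q\le0$.

Put $\mu=1+\eps\phi_w$, which is positive for small $\eps$, and $\alpha=q+\eps D_x\phi$. By the chain rule there is $(-\hat q,\hat X)\in\bar J^{2,+}v(x_j)$ with
\[
\mu\hat q=\alpha,\qquad X\alpha\cdot\alpha=\mu\hat X\alpha\cdot\alpha+\eps D^2\phi\,\hat\alpha\cdot\hat\alpha,
\]
where $\hat\alpha=(\alpha,-\hat q\cdot\alpha)\to(\theta_0,-1)$. Since $v$ is a subsolution, one of the inequalities $\hat X\alpha\cdot\alpha\ge0$ and $|\hat q|\le v(x_j)$ holds for infinitely many $j$. In the first case,
\[
\eps D^2\phi\,\hat\alpha\cdot\hat\alpha\le X\alpha\cdot\alpha-Yq\cdot q\le3\eps|D_x\phi|^2/K,
\]
and (b) follows. In the second case $W(x_0)=1$, because $|\hat q|\to1$, and
\[
|q+\eps D_x\phi|-|q|\le\mu v(x_j)-W(y_j)=v(x_j)-W(y_j)+\eps\phi_w\,v(x_j).
\]
Dividing by $\eps$ and using \eqref{gap}, we obtain (a).
\end{proof}

\begin{lem}\label{structure}
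Let $(x,\theta)\in J$ and $x^*=x-(1-W(x))\theta$. Then $x^*+\theta\in\partial\Omega$, and
\begin{equation}\label{ray}
(x^*+t\theta,\theta)\in J,\qquad W(x^*+t\theta)=1-t\qquad\text{for }0\le t<1.
\end{equation}
Moreover, $0$ lies in the convex hull of $\{\theta':(x^*,\theta')\in J\}$.
\end{lem}

\begin{proof}
\emph{Step 1: the case $W(x)<1$.} Put $G=\Omega\times(-\infty,1)$, $\nu=(\theta,-1)$ and
\[
E=\{(y,W(y))\in G:(y,\theta)\in J\}.
\]
The set $E$ is closed in $G$. We claim that if $P\in E$, $b\ne0$ and the segment $[P,P+b\nu]$ lies in $G$, then $P+b\nu\in E$.

Suppose not. Write the points of $\R^{n+1}$ as $P+\tau b\nu+Q$ with $Q\perp\nu$. Choose $\rho$ so small that the cylinder $C=\{-\rho\le\tau\le1,\ |Q|\le\rho\}$ lies in $G$ and its face $\{\tau=1\}$ misses $E$. The function $\phi=\exp(\tau)-3|Q|^2/\rho^2$ equals $1$ at $P$ and is less than $1$ on the other faces. So its maximum points on $E\cap C$ are interior to $C$. Note that $\partial_\theta^2\phi>0$.

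Let $(y_N,\theta_N)$ maximize $N\theta\cdot\theta'+\phi(y,W(y))$ over all $(y,\theta')\in J$ with $(y,W(y))\in C$. As $N\to\infty$ we have $\theta_N\to\theta$, and $(y_N,W(y_N))$ accumulates at maximum points of $\phi$ on $E\cap C$. For large $N$, Lemma \ref{doubling} thus applies, and (b) holds for every $K$ because $W(y_N)<1$. Hence $\partial_{\theta_N}^2\phi\le0$ at $(y_N,W(y_N))$. Letting $N\to\infty$ gives a contradiction.

By the claim, the line through $(x,W(x))$ in direction $\nu$ stays in $E$ until it leaves $G$. Since $W$ vanishes exactly on $\partial\Omega$, it leaves $G$ at height $0$ in one direction and at height $1$ in the other. This proves \eqref{ray} and $x^*+\theta\in\partial\Omega$.

\emph{Step 2: the case $W(x)=1$.} It suffices to show that $(x,\theta)$ is a limit of elements of $J$ at which $W<1$, for then we can pass to the limit in Step 1. If it is not, take $\xi=\theta$ and $\phi=2(1-w)+(1-w)^2$. Let $(y,\theta')\in J$ with $y$ near $x$. If $\theta'$ is near $\theta$, then $W(y)=1$ and $h(y,\theta')\le1$. Otherwise $h(y,\theta')<1$, because $\phi(y,W(y))$ is small. So Lemma \ref{doubling} applies at $(x,\theta)$. But there $\partial_\theta\phi=\partial_\theta^2\phi=2$ and $D_x\phi=0$, so both (a) and (b) fail for $K=\frac12$.

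\emph{Step 3: the convex hull.} Suppose the last assertion is false. Since $J$ is closed, there are $\xi'\in\R^n$ and $\rho>0$ such that $\xi'\cdot\theta'\le-2$ on the compact set
\[
\Sigma=\{(y,\theta')\in J:\ W(y)=1,\ |y-x^*|\le\rho\}.
\]
Let $\psi(y)=-c_1|y-x^*|^2$ with $c_1\rho^2>2|\xi'|$, and let $(x_0,\theta_0)$ maximize $\xi'\cdot\theta'+\psi(y)$ over $\Sigma$. Then $|x_0-x^*|<\rho$. Put $\xi=\xi'+\theta_0$, so that $\xi\cdot\theta_0\le-1$. The pair $(x_0,\theta_0)$ also maximizes $\xi\cdot\theta'+\psi(y)$ over $\Sigma$, and $\theta_0$ is the only maximizing direction at $x_0$. Let
\[
\phi(y,w)=\psi(y)+c_2(1-w)+c_3(1-w)^2 .
\]
Choose $c_2$ so that $\partial_{\theta_0}\phi(x_0,1)=-\frac12$. Then (a) fails for $K=\frac14$. Choose $c_3$ so large that (b) fails too.

To reach a contradiction, it remains to check the hypothesis of Lemma \ref{doubling}. Let $(y,\theta')\in J$ with $y$ near $x_0$. If $\theta'$ is near $\theta_0$, let $y^*=y-(1-W(y))\theta'$. By \eqref{ray}, $(y^*,\theta')\in\Sigma$. Along the short segment from $y^*$ to $y$, the derivative of $h$ is $\partial_{\theta'}\phi<0$. So $h(y,\theta')\le h(y^*,\theta')\le h(x_0,\theta_0)$. If $\theta'$ is outside a fixed neighborhood of $\theta_0$, then $h(y,\theta')<h(x_0,\theta_0)$ for $y$ close enough to $x_0$, because $J$ is closed and the maximizing direction at $x_0$ is unique.
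\end{proof}

It remains to see how these segments meet the boundary. Call $z\in\partial\Omega$ \emph{regular} if there is a closed convex cone $\Gamma\ne\R^n$ with nonempty interior such that $d(z+ry)/r\to\dist(y,\Gamma)$ for every $y$ as $r\downarrow0$. Let
\[
\Gamma^\circ=\{e:e\cdot y\le0\text{ for all }y\in\Gamma\}.
\]
A unit vector $e$ belongs to $\Gamma^\circ$ if and only if $\dist(e,\Gamma)=1$.

We will use a consequence of \eqref{cone}; compare \cite{SWY}. If the unit vectors $e,e'$ make an angle $\beta$, then $|e-e'/2|\le(1+\beta^2)/2$. So every supersolution $U$ satisfies
\begin{equation}\label{turn}
\frac{U(z+re'/2)}{r/2}\ge(1-\beta^2)\,\frac{U(z+re)}{r}\qquad\text{if }d(z+re)=r .
\end{equation}
If only $d(z+re)=r+o(r)$, the factor becomes $1-\beta^2-o(1)$. Note that $I$ such steps with $\beta\le\pi/I$ produce a factor of at least $1-\pi^2/I$.

\begin{lem}\label{normal}
If the end point $z=x^*+\theta$ of a segment \eqref{ray} is regular, then $-\theta\in\Gamma^\circ$.
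\end{lem}

\begin{proof}
Let $m(r)$ be the maximum of $v/r$ on $\bar\Omega\cap\partial B_r(z)$. Since $v(z-r\theta)=r$, we have $m(r)\ge1$. For small $r$ we have $v<1$ in $\Omega\cap B_r(z)$, and we apply Lemma \ref{sub}(i) in this set. With the vertex at $z$, it shows that $m(r)$ decreases to some $\ell\ge1$ as $r\downarrow0$. With vertices at nearby boundary points, it shows that
\[
v(x)\le(\ell+o(1))\,d(x)\qquad\text{as }x\to z .
\]
Hence $1\le\ell\dist(-\theta,\Gamma)$, and it suffices to prove $\ell\le1$.

For each small $r$ there is a unit vector $e_r$ with $W(z+re_r)\ge v(z+re_r)\ge\ell r$. The last display gives $\dist(e_r,\Gamma)\to1$, so $e_r$ approaches $\Gamma^\circ$. Let $e\in\Gamma^\circ$ be the unit vector with $-e\cdot\theta=\dist(-\theta,\Gamma)$. As $\Gamma^\circ$ is a convex cone containing no line, we can pass from $z+2^Ir\,e_{2^Ir}$ to $z+re$ by $I$ steps of type \eqref{turn}, through directions within $o(1)$ of $\Gamma^\circ$. Letting $r\to0$ and then $I\to\infty$, we find $\liminf_{r\to0}W(z+re)/r\ge\ell$. Now apply \eqref{cone} at $z+rRe$, and let $r\to0$ and then $R\to\infty$. This gives $\liminf_{r\to0}W(z+ry)/r\ge\ell\,e\cdot y$ for $e\cdot y>0$. In particular, for $\kappa>0$,
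\begin{equation}\label{steep}
\liminf_{r\to0}\frac{W(z-r\theta+\kappa re)}{r}\ge1+\ell\kappa .
\end{equation}

On the other hand, $v=W=r$ at $z-r\theta$, and $d(z-r\theta)\ge r/\max v$. By Lemma \ref{sub}(ii) and \eqref{cone}, for small $\kappa$ we have $v/W\ge1-C\kappa$ in $B_{2\kappa r}(z-r\theta)$, with $C$ independent of $r$ and $\kappa$. Given $k>1$, choose $\kappa$ with $1-C\kappa>\gamma_k$. By Lemma \ref{select}(ii), $W$ is $k$-Lipschitz in this ball. Then \eqref{steep} gives $\ell\le k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
Suppose that $u>U$ somewhere, and take $v$, $W$ and $J$ as above. By Lemma \ref{structure} there is $x^*\in Z$ from which segments \eqref{ray} issue, with $0$ in the convex hull of their directions. We have $u(x^*)>U(x^*)$ by Lemma \ref{select}(iii).

Let $y=x^*+t\theta$, $0<t<1$, lie on one of these segments. By Lemma \ref{sub}(iii) and \eqref{onZ}, $L_v(y)\le1$. So every blow-up of $v$ at $y$ is $1$-Lipschitz and has slope $-1$ along the whole line $\R\theta$. Such a function equals $-\theta\cdot z$. Hence $Dv(y)=-\theta$, that is, $Du(y)=-u(x^*)\theta$. Thus $x^*$ is a hub of $u$, contrary to the hypothesis. If $\partial\Omega$ is of class $C^1$, every boundary point is regular and $\Gamma$ is a half-space, so the rays are orthogonal to $\partial\Omega$ by Lemma \ref{normal}.
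\end{proof}

\section{Proofs of the other theorems}

We begin with Perron's method and a source of supersolutions.

\begin{lem}\label{perron}
Let $U$ be a supersolution. The supremum $u$ of all subsolutions below $U$ is a ground state, and $u=U$ on $H$.
\end{lem}

\begin{proof}
For $y\in H$, the cone $U(y)(1-|\cdot-y|)_+$ is a subsolution, and it lies below $U$ by \eqref{cone}. So $u=U$ on $H$. The competing subsolutions are uniformly Lipschitz, so $u$ is a subsolution.

Suppose $\varphi$ touches $u$ from below at $x$, with $|D\varphi|<u$ or $\Delta_\infty\varphi>0$ there. Then $u(x)<U(x)$, since otherwise $\varphi$ would touch $U$. Replacing $u$ near $x$ by $\max\{u,\varphi+\eps-|\cdot-x|^4\}$, with $\eps$ small, gives a larger subsolution below $U$. This is impossible. Finally, the zero set of $u$ in $\Omega$ is open by \eqref{cone}, so it is empty.
\end{proof}

The distance $d$ is a minimum of cones and is a supersolution. We denote by $\bar u$ the ground state that Lemma \ref{perron} gives for $U=d$. By Lemma \ref{sub}(ii), it is the largest subsolution bounded by $1$, so it is the maximal ground state of \cite{DRS}.

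For a nonempty closed set $A\subset\partial\Omega$, write $d_A=\dist(\cdot,A)$ and $H_A=\{x\in H:d_A(x)=1\}$.

\begin{lem}\label{weights}
Let $0<c<1$, and suppose that $d_A\le1$ at all points of $\Omega$ where $c\,d_A\le d$. Then $\min\{d,c\,d_A\}$ is a supersolution, equal to $c$ on $H_A$ and to $1$ on $H\setminus H_A$. The hypothesis holds for all $c$ close to $1$ if $d_A\le1$ in a neighborhood of $H_A$.
\end{lem}

\begin{proof}
A function $\varphi$ touching the minimum from below also touches a cone $|\cdot-z|$ or $c|\cdot-z|$ with $z\in\partial\Omega$. So $\Delta_\infty\varphi\le0$, and either $|D\varphi|=1\ge d$ or $|D\varphi|=c\ge c\,d_A$. The values on $H$ follow from the hypothesis. If the hypothesis fails along a sequence $c_j\uparrow1$, there are points with $1<d_A(x_j)\le d(x_j)/c_j$. They accumulate on $H_A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
A convex domain is star-shaped with respect to every ball it contains. So we assume that $\Omega$ is star-shaped with respect to $B_1(0)$.

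\emph{Step 1: the hubs of $\bar u$ lie in $H$.} For $0<t<1$ and $x\in\bar\Omega$, let
\[
u_t(x)=\max\{\bar u(y)^{1-t}(1-|z|)^t:\ x=(1-t)y+tz,\ y\in\bar\Omega,\ |z|\le1\},
\]
with $u_t(x)=0$ if there is no such pair. This function is upper semicontinuous. Where it is positive, a maximizing pair has $y\in\Omega$ and $|z|<1$. So $x\in\Omega$ there, and varying $y$ shows that $u_t$ is continuous. Thus $u_t\in C(\bar\Omega)$, $u_t=0$ on $\partial\Omega$, and $u_t\le1$.

We show that $u_t$ is a subsolution. At its zeros, test functions have zero gradient. Elsewhere we take logarithms. The subsolution condition then says that a function $\psi$ touching the logarithm from above, with $q=D\psi$ and $|q|>1$, satisfies $D^2\psi\,q\cdot q\ge-|q|^4$. Let such a $\psi$ touch $\log u_t$ at $x$, let $(y,z)$ be a maximizing pair, and put $b(z')=\log(1-|z'|)$. For $(y',z')$ near $(y,z)$,
\[
(1-t)\log\bar u(y')+t\,b(z')\le\psi\big((1-t)y'+tz'\big),
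\]
with equality at $(y,z)$. Varying $z'$ shows that $q$ is a supergradient of $b$ at $z$. Since $|q|>1$, we have $z\ne0$, $Db(z)=q$ and $D^2b(z)\,q\cdot q=-|q|^4$. Taking $y'=y+\zeta$ and $z'=z+\zeta$, we see that
\[
\chi(y+\zeta)=\frac{\psi(x+\zeta)-t\,b(z+\zeta)}{1-t}
\]
touches $\log\bar u$ from above at $y$, with gradient $q$. Hence
\[
D^2\psi\,q\cdot q=(1-t)D^2\chi\,q\cdot q+t\,D^2b\,q\cdot q\ge-|q|^4,
\]
as required.

By maximality, $u_t\le\bar u$. Taking $z=0$ gives $\bar u((1-t)y)\ge\bar u(y)^{1-t}$ for all $y\in\Omega$. Let $y=x+\tau\theta$, $0<\tau<1$, lie on a ray of $\bar u$ from $x$. Then $D\log\bar u(y)=-\theta/(1-\tau)$, and differentiation at $t=0$ yields $y\cdot\theta/(1-\tau)\ge-\log\bar u(y)$. Letting $\tau\to0$, we get
\[
x\cdot\theta\ge-\log\bar u(x).
\]
If $x$ is a hub, a convex combination of these inequalities gives $\bar u(x)\ge1$. Since $\bar u\le d$, we have $x\in H$.

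\emph{Step 2: every ground state $U$ is constant on $H$} (compare \cite[Theorem 2.4]{Yu}). If $x_1\in H$, then the segment $S=[0,x_1]$ lies in $H$, because $\Omega$ is star-shaped with respect to $B_1(0)$. Let $x\in S$ not be an end point, and let $y$ minimize $U$ on $\partial B_{1/2}(x)$. By \eqref{slope}, $U(y)\le U(x)/2$ and $L_U(y)\ge U(x)$. So $d(y)\le\frac12$ by \eqref{cone}. It follows that $|y-x'|\ge\frac12$ for all $x'\in S$, and therefore $y-x$ is orthogonal to $S$. For $x'\in S$, \eqref{cone} now gives
\[
U(x')\big(\tfrac12-|x'-x|^2\big)\le U(x')\big(1-|y-x'|\big)\le U(y)\le\tfrac12U(x).
\]
Exchanging $x$ and $x'$, we obtain $|U(x')-U(x)|\le C|x'-x|^2$. Hence $U(x_1)=U(0)$.

\emph{Step 3.} Let $U$ be a ground state with $\max U=1$. Then $U\le\bar u\le d$, so the maximum is attained on $H$, and $U=1$ on $H$ by Step 2. By Step 1, $\bar u\le U$ at every hub of $\bar u$. Theorem \ref{comparison} gives $U=\bar u$.
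\end{proof}

\begin{proof}[Proof of Theorem \ref{dumbbell}]
Here $H=\{\pm5e_1\}$. The boundary consists of two open circular arcs and the segments $F_\pm=[-a_0,a_0]\times\{\pm\delta\}$, where $a_0=5-\sqrt{1-\delta^2}$. The four corners are reentrant, so every boundary point is regular.

Let $u$ and $U$ be ground states with $u>U$ somewhere. Take the hub $x^*$ from the proof of Theorem \ref{comparison}, so that $u(x^*)>U(x^*)$, and apply Lemma \ref{normal} to its segments \eqref{ray}. If one of them ends on an arc, it is a radius, and $x^*\in H$. A segment that ends on $F_\pm$ ends at the point of $F_\pm$ nearest to $x^*$. These two nearest points are at distance $2\delta<2$, so unit segments from $x^*$ to them cannot have opposite directions. As $0$ is in the convex hull of the directions, some segment must end on an arc. Thus $x^*\in H$, and a ground state is determined by its values at $\pm5e_1$.

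Let $A=\partial D_\delta\cap\{x_1\le-4\}$. Define $U=\min\{d,\delta d_A\}$ for $x_1\le0$, and $U=d$ for $x_1\ge0$. For $x_1\le-4$ we have $d_A=d\le1$. For $-4\le x_1\le0$ we have $d\le\delta$, so $\delta d_A\le d$ implies $d_A\le1$. In particular $U=d$ near $\{x_1=0\}$. As in Lemma \ref{weights}, $U$ is a supersolution, with $U(-5e_1)=\delta$ and $U(5e_1)=1$.

Let $c_\delta$ be the infimum of $u(-5e_1)$ over ground states with $u(5e_1)=1$. By Lemma \ref{perron}, $c_\delta\le\delta$. A minimizing sequence is uniformly Lipschitz by Lemma \ref{sub}(ii). A subsequence converges to a solution $w$, which is positive by \eqref{cone}. Hence $c_\delta=w(-5e_1)>0$. For $c\in[c_\delta,1]$, the supersolution $\min\{d,(c/c_\delta)w\}$ has the values $(c,1)$ on $H$, and Lemma \ref{perron} gives a ground state with these values. Reflection and multiplication by constants complete the proof.
\end{proof}

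\begin{proof}[Proof of Theorem \ref{nonsimple}]
By Lemmas \ref{perron} and \ref{weights}, there is a continuum of pairwise nonproportional ground states as soon as $\emptyset\ne H_A\ne H$ and $d_A\le1$ near $H_A$.

In case (i), $H=\{\pm\ell e_1\}$. Take $A=\partial\Omega\cap\{x_1\le-\ell/2\}$, so that $H_A=\{-\ell e_1\}$. Given $y$ with $|y|\le\ell$, there is a unit vector $\omega$ with $\omega_1\le\ell/2$ and $\omega\cdot y\ge\ell|y|/2$. Then $d_A(-\ell e_1+y)\le|y-\omega|\le1$.

In case (ii), split $H$ into disjoint nonempty compact sets $H_1$ and $H_2$. A point of a $C^1$ boundary is at distance $1$ from at most one point of $H$. So for small $\eta>0$, the set $A=\{z\in\partial\Omega:\dist(z,H_1)\le1+\eta\}$ has $H_A=H_1$. Moreover $d_A=d\le1$ near $H_1$.

For the last assertion, let $\eta>0$ be small, $x^0=(\eta-2,0)$ and $z=(-1,0)$. Let $T$ be the set of points at distance less than $1$ from the segment $[x^0,0]$, and let $\Omega=T\setminus\{z\}$. Then $H=\{0\}$.

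We apply Lemma \ref{weights} with $A=\partial T\cap\{x_1\le-1\}$ and $c=0.9$. For $x_1\le-1$ we have $d_A\le1$. For $x_1>-1$, put $\alpha=x_1+1$ and $\beta=1-|x_2|$. Then
\[
d_A^2=\alpha^2+\beta^2,\qquad d\le\beta,\qquad d^2\le\alpha^2+(1-\beta)^2 .
\]
If $1<d_A\le d/0.9$, then $\beta\ge d>0.9$ and $\alpha^2<0.24$. This gives $d^2<0.25$, which is absurd. So the lemma applies, and Lemma \ref{perron} gives a ground state $w$ with $w(0)=1$ and $w(x^0)\le0.9$.

By \eqref{cone}, $w(z+e_1/2)\ge\frac12$. Also $d=|\cdot-z|$ in $\bar B_{1/2}(z)$. Iterating \eqref{turn}, we find $\rho\in(0,\frac14)$, independent of $\eta$, with $w\ge0.99\rho$ on $\partial B_\rho(z)$. Take $\eta\le\rho/50$. The cone $g=0.95(1-|\cdot-x^0|)_+$ then satisfies $g\le0.95(\rho+\eta)<w$ on $\partial B_\rho(z)$. So the function equal to $w$ in $B_\rho(z)$, and to $\max\{w,g\}$ elsewhere, is a subsolution bounded by $1$. Therefore $\bar u(x^0)\ge0.95>w(x^0)$, while $\bar u(0)=w(0)=1$.
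\end{proof}

\end{document}
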